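\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\Hol}{\mathrm{Hol}}

\begin{document}
\title{\textsc{Factorization of $p$-adic Rankin-Selberg $L$-functions over Totally Real Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a totally real field and $p$ an odd prime unramified in $F$. We prove that the cyclotomic $p$-adic Rankin-Selberg $L$-function of an ordinary Hilbert modular form against its dual is the product of the $p$-adic zeta function of $F$ and the adjoint $p$-adic $L$-function. For $F=\mathbb{Q}$ this is a theorem of Dasgupta. The result is unconditional: in particular Leopoldt's conjecture is not assumed. The proof uses no Euler system. We compare a $p$-adic and a complex trace formula, whose geometric sides are sums of CM values of Eisenstein series. The ratio of these values is read off from a $p$-adic limit of theta lifts of the Hasse invariant on $\mathrm{SU}(1,n)$.
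\end{abstract}

\section{Introduction}
The complex $L$-function of a direct sum is the product of the $L$-functions of the summands. For $p$-adic $L$-functions this is formal only if the sum has enough critical values. When it has none, its $p$-adic $L$-function is defined by specializing a larger family, and no interpolation formula relates it to the summands. Two basic instances have been settled over $\mathbb{Q}$. Gross \cite{Gr} factored the Katz $p$-adic $L$-function of an imaginary quadratic field along the cyclotomic line. Dasgupta \cite{Da} proved the $p$-adic form of
$$L(s,\pi\times\tilde\pi)=\zeta(s)\,L(s,\ad\pi)$$
for ordinary elliptic modular forms. In this paper we prove the latter over totally real fields.

Let $F\neq\mathbb{Q}$ be totally real, of degree $d$ and discriminant $D$, and let $p\nmid 2D$. Let $\pi$ be a cuspidal representation of $\mathrm{GL}_2(\A_F)$ of cohomological weight $(k_\sigma)_\sigma$, unramified and ordinary at all $\fp|p$. Write $\alpha_\fp,\beta_\fp$ for its Hecke parameters, with $\alpha_\fp$ the ordinary one, and put $\xi_\fp=\beta_\fp/\alpha_\fp$. Let $S$ be a finite set of primes not dividing $p$, containing those where $\pi$ ramifies. Let $f\in\pi$ be the ordinary stabilization of the newform with its Euler factors at $S$ removed, and choose a tame level $\fN$ for $f$ with support $S$. We write $q_v$ for the norm of a prime $v$.

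We denote by $\kappa$ a continuous character of $\mathbb{Z}_p^\times$, and identify an integer $j$ with $x\mapsto x^j$. Put $\kappa^\vee(x)=x/\kappa(x)$. The three objects to be compared are the following.
\begin{itemize}
\item Hida's $p$-adic Rankin product \cite{H2} on the diagonal, $\cL^S(f\otimes f^\vee,\kappa)$ (Definition \ref{RS}). None of its values is in the range of interpolation.
\item The Deligne-Ribet function $\zeta_p(\kappa)$ \cite{DR}. On odd $\kappa$ it is determined by $\zeta_p(j)=\zeta_F(j)\prod_{\fp|p}(1-q_\fp^{-j})$ for odd $j<0$. On even $\kappa$ we set $\zeta_p(\kappa)=\zeta_p(\kappa^\vee)$. Put $\zeta^S_p(\kappa)=\zeta_p(\kappa)\prod_{v\in S}(1-\kappa(q_v)^{-1})$.
\item The critical values of the adjoint $L$-function. For $n$ odd and positive and $j\in\{n,1-n\}$ put
\end{itemize}
\begin{equation}\label{alg}
L^S_{\mathrm{alg}}(j,\ad\pi)=\frac{c_\infty(j)}{2^{d+1}N\fN}\prod_{\fp|p}\frac{(1-q_\fp^{n-1})(1-\xi_\fp q_\fp^{n-1})(1-\xi_\fp q_\fp^{-n})}{(1-\xi_\fp)(1-\xi_\fp q_\fp^{-1})}\cdot\frac{L^S(j,\ad\pi)}{L^S(1,\ad\pi)},
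\end{equation}
where $L^S$ omits the factors at $S$ and at infinity, and
$$c_\infty(n)=D^{n-\frac32}\prod_\sigma\frac{\Gamma(n)\Gamma(k_\sigma+n-1)}{(2\pi)^{2n-2}\Gamma(k_\sigma)},\qquad
c_\infty(1-n)=D^{-1}\prod_\sigma\frac{-(2\pi i)^{n+1}\Gamma(k_\sigma-n)}{2\Gamma(k_\sigma)}.$$

\begin{theorem}\label{main}
Let $n$ be odd with $3\le n\le k_\sigma-4$ for all $\sigma$. Then for $j\in\{n,1-n\}$,
$$\cL^S(f\otimes f^\vee,j)=\zeta_p^S(j)\,L^S_{\mathrm{alg}}(j,\ad\pi).$$
\end{theorem}

Now let $\mathbf{f}$ be a Hida family with coefficient ring $\mathbb{I}$. We assume that, for every bound, the members which are unramified at $p$ and have all weights above that bound are Zariski dense. This holds for the ordinary family through any ordinary cohomological newform of level prime to $p$.

\begin{theorem}\label{family}
There is a unique element $\cL^S(\ad\mathbf{f},\kappa)$ of the total quotient ring of $\mathbb{I}[[\mathbb{Z}_p^\times]]$ which takes the values (\ref{alg}) at the pairs $(\pi,j)$ of Theorem \ref{main} outside a nowhere dense Zariski closed set. It satisfies
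$$\cL^S(\mathbf{f}\otimes\mathbf{f}^\vee,\kappa)=\zeta^S_p(\kappa)\,\cL^S(\ad\mathbf{f},\kappa).$$
\end{theorem}

\begin{remark}
Up to normalization, (\ref{alg}) is the interpolation formula of the adjoint (symmetric square) $p$-adic $L$-function. This function was constructed by Schmidt \cite{Sc} and Hida \cite{H1} over $\mathbb{Q}$; for totally real fields see \cite{Ro}. We do not use these constructions. Other choices of test vectors at $S$ are covered by Theorem \ref{transfer}.
\end{remark}
\begin{remark}
Dasgupta also allows a twist by an auxiliary Dirichlet character. The only twists treated here are the cyclotomic ones, given by $\kappa$.
\end{remark}

\noindent\underline{Comparison to Literature}\\
Gross compares elliptic units with circular units. Dasgupta compares Beilinson-Flach units with circular units at weight one points. None of these units is available over a general $F$. B\"uy\"ukboduk and Sakamoto \cite{BS} formulated the expected extension of Gross' formula to CM fields, proved its algebraic counterpart, and studied Rankin-Selberg factorizations for CM families. Betina and Hsieh \cite{BH} compared an improved Katz $p$-adic $L$-function with $\zeta_p$ at the trivial character, in work which assumes Leopoldt's conjecture. We know of no published proof of Theorem \ref{family} for any $F\neq\mathbb{Q}$.\\

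\noindent\underline{Our Idea}\\
The number $\cL^S(f\otimes f^\vee,n)$ is a diagonal matrix entry of multiplication by a $p$-adic Eisenstein series $\cE_n$ of weight zero. The complex Rankin-Selberg integral is the same entry for the real analytic Eisenstein series $E(n)$. We compute the first by a trace formula of Dwork-Monsky type \cite{Mo}, and the second by the method of Zagier and Jacquet-Zagier \cite{Za,JZ}. After inserting a high power of $U_p$, both are sums over the same CM points, with weights which agree in the limit. So it is enough to prove the following (see Section \ref{setup} for the terms).

\begin{theorem}\label{CM}
Let $n\geq3$ be odd. For every canonical CM cycle $Z$,
$$\cE_n(Z)=c_n\,E(n)(Z),\qquad c_n=2^{-d}\,\frac{\zeta_p(n)}{\zeta_F(n)}\prod_{\fp|p}(1-q_\fp^{n-1}).$$
\end{theorem}

This is a form of Gross' formula, and we need it for every $p$-ordinary CM extension of $F$. To prove it we lift high powers of the Hasse invariant from $\mathrm{SU}(1,n)$ to $\mathrm{SL}_2$, using Kudla's theta kernel \cite{Ku}. The constant terms of the lifts are Hecke $L$-values which tend to the left side. The lifts converge to a $p$-adic form of the non-classical weight $1-n$. By Siegel's formula, the $n$-th derivative of this limit is a classical Eisenstein series of weight $1+n$. This identifies the limit, and Serre's argument \cite{S2} then gives its constant term. The passage between weights $1-n$ and $1+n$ by differential operators is the $p$-adic functional equation of Katz \cite{K2}; Wan \cite{Wa} uses it to study non-classical limits of Eisenstein series on unitary groups. We approximate the constant function by powers of the Hasse invariant rather than by Eisenstein series, so we never need $\zeta_p$ to have a pole.\\

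\noindent\underline{An example}\\
The constants can be tested over $\mathbb{Q}$. Take $f=\Delta$, $p=13$, $n=3$, and compute modulo $13$. Then $\cE_3\equiv\sum m^2\sigma_7(m)q^m$. The coefficient of $q^{13}$ in $\Delta\cE_3$ is $9$ and $\tau(13)\equiv8$, so the left side of Theorem \ref{main} is $9/8\equiv6$. On the right, $\zeta_{13}(3)\equiv\zeta(-9)\equiv6$ and $L_{\mathrm{alg}}(3,\ad\Delta)\equiv1/14\equiv1$.\\

Section \ref{setup} contains the definitions. Sections \ref{eis} and \ref{theta} prove Theorem \ref{CM}. Section \ref{trace} proves the two trace formulas, and Section \ref{final} deduces the factorization.

\section{Set Up and Formulation}\label{setup}
We fix $\mathbb{C}\simeq\mathbb{C}_p$ and regard complex numbers as $p$-adic numbers. Limits of sequences are $p$-adic. We write $\cO=\cO_F$, $\A_f$ for the finite adeles of $F$, $\A^p$ for their prime-to-$p$ part, and $|\cdot|$ for the idelic norm. The letter $N$ denotes the norm, or a product over the real places $\sigma$. Multiplicative Haar measures give the local units volume one. Throughout, $n\geq3$ is odd.

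\subsection{Hilbert Modular Forms}
Let $G=\mathrm{GL}_{2/F}$, with upper triangular Borel subgroup $B$, and let
$$X=G(F)\backslash(\fH^\pm)^d\times G(\A_f)/K,\qquad K=K^pK_p.$$
Here $K_p$ is maximal or Iwahori, and $K^p$ is so small that stabilizers of points are central. Let $Y$ be the ordinary locus in the rigid analytic minimal compactification. It is an affinoid. We identify it with the multiplicative ordinary locus at Iwahori level. Let $\phi$ be the quotient by the canonical subgroup, an overconvergent lift of Frobenius to $Y$. We use the following standard facts.
\begin{itemize}
\item The operator $U_p$ is $p^{-d}\mathrm{tr}_\phi$, the weight sheaves being identified by an integral isomorphism. It is compact on overconvergent cusp forms of any sufficiently small positive radius \cite{AIP}.
\item The projector $e=\lim U_p^{\nu!}$ is continuous for the supremum norm on $Y$. If all $k_\sigma\geq3$, its image on cusp forms is the space of classical ordinary cusp forms of Iwahori level \cite{H3,TX}.
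\end{itemize}

Let $\cK\subset M_2(F)$ be a CM field, $\tau_0$ one of its fixed points, and $g\in G(\A_f)$. The associated \emph{CM cycle} $Z$ is the sum of the points $[\tau_0,tg]$ over $\cK^\times\backslash\A_{\cK,f}^\times gK/K$. The value of a function on $Z$ is the sum of its values. We call $Z$ \emph{canonical} if its abelian varieties have ordinary reduction and $g_p^{-1}\cO_{\cK,p}\,g_p\subset M_2(\cO_p)$.

\subsection{Eisenstein Series}
Let $\Phi$ be a Schwartz function on $(\A^p)^2$, extended at $p$ by the characteristic function of $\cO_p^2$. Write $\tau=x+iy$ and put
$$\Phi_s(\tau,g)=\bigl(\pi^{-s}\Gamma(s)\bigr)^d|Ny|^s|\det g|^s\int_{\A_f^\times}\Phi((0,t)g)|t|^{2s}d^\times t,\qquad
E(\Phi,s)=\sum_{\gamma\in B(F)\backslash G(F)}\Phi_s\circ\gamma.$$
Let $\psi$ be the standard additive character, and let $\tilde\Phi(a,\xi)=\int\Phi(a,b)\psi(-\xi b)\,db$, with the self-dual measure.

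We say that a function on $Y$ has coefficients $A$ if, for each $u\in\A^{p\times}$, its expansion at the cusp $(\infty,\mathrm{diag}(u,1))$ is $\sum_{m\gg0}A(mu)q^m$. The weight zero part of Katz' Eisenstein measure \cite{K2} consists of the functions $\cE_\kappa(\Phi)$ on $Y$ with coefficients
\begin{equation}\label{coef}
A(u)=\mathbf{1}_{\cO_p^\times}(u_p)\int_{\A^{p\times}}\tilde\Phi(tu^p,t^{-1})\,\kappa(|t^2u^p|)\,|t|^{-1}d^\times t.
\end{equation}
They vanish at all cusps of $Y$. Theorem \ref{CM} refers to $\cE_n(\Phi)$ and $E(\Phi,n)$ for an arbitrary $\Phi$. If $\Phi^\vee$ is obtained by exchanging the variables of $\tilde\Phi$, then
\begin{equation}\label{feq}
E(\Phi,s)=E(\Phi^\vee,1-s),\qquad\cE_\kappa(\Phi)=\cE_{\kappa^\vee}(\Phi^\vee).
\end{equation}
The first identity is classical. The second is the substitution $t\mapsto(tu^p)^{-1}$ in (\ref{coef}).

\begin{definition}\label{RS}
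Let $\Phi_\fN$ be the characteristic function of $\fN_v\times\cO_v^\times$ at $v\in S$, and of $\cO_v^2$ elsewhere. For an ordinary cusp form $f'$ of tame level $\fN$, let $\mathrm{pr}_f(f')$ be the first Fourier coefficient of its $\pi$-component, divided by that of $f$. Put
$$\cL^S(f\otimes f^\vee,\kappa)=\mathrm{pr}_f\bigl(e(f\cdot\cE_\kappa(\Phi_\fN))\bigr).$$
\end{definition}
This is the construction of \cite{H2} for two forms of equal weight. Applied to $\mathbf{f}$, it gives an element $\cL^S(\mathbf{f}\otimes\mathbf{f}^\vee,\kappa)$ of $\mathrm{Frac}(\mathbb{I})\otimes_\mathbb{I}\mathbb{I}[[\mathbb{Z}_p^\times]]$. That element specializes to the above outside a proper closed subset of $\mathrm{Spec}\,\mathbb{I}$.

\section{Eisenstein Series at CM Points}\label{eis}
Let $l_0$ be sufficiently divisible. Let $h$ be a form of parallel weight $l_0$ on $\mathrm{SL}_2(\cO)$ which lifts a power of the Hasse invariant and has $q$-expansion $\equiv1\bmod p$. From now on
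$$M=\nu!,\qquad l=l_0M,\qquad\nu\to\infty.$$
Thus $u^M\to1$ for every unit $u$ of $\cO_{\mathbb{C}_p}$.

Let $\Delta\subset\cO^\times$ have finite index and fix $\Phi$. For $\tau\in\fH^d$ define, by Hecke summation,
$$G_l(\tau,\Phi)=\frac{(\pi^{-n}\Gamma(n))^d}{[\cO^\times:\Delta]}\sum_{(a,b)\in(F^2-0)/\Delta}\Phi(a,b)\,N\Bigl(\frac{a\bar\tau+b}{\bar\tau-\tau}\Bigr)^{l}\frac{(Ny)^n}{|N(a\tau+b)|^{2n}}.$$
We also use this for $l=0$. For $g\in G(\A^p)$, the value $E(\Phi,n)(\tau,g)$ is the integral of $|\det tg|^nG_0(\tau,tg\Phi)$ over the classes of central elements $t$. This is a finite sum.

\begin{lemma}\label{nearly}
For even $l>2n$ the form $G_l$ is nearly holomorphic of weight $l$. Its term of degree zero in the $y_\sigma^{-1}$ is
$$\frac1{[\cO^\times:\Delta]}\sum_{(a,\xi)/\Delta,\ a\xi\gg0}\tilde\Phi(a,\xi)\,|Na|^{l-n}|N\xi|^{n-1}q^{a\xi}.$$
\end{lemma}
\begin{proof}
The terms with $a=0$ give zeta values of even characters at $2n-l$, which vanish. For $a\neq0$ apply Poisson summation in $b$. The frequency $\xi=0$ gives a multiple of $(Ny)^{1-n}$. For $\xi\neq0$, the continued integral
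$$\int_\mathbb{R}(b+a\bar\tau)^{l-n}(b+a\tau)^{-n}e^{-2\pi i\xi b}db$$
is zero if $a\xi<0$. If $a\xi>0$, it is $-2\pi i\,\mathrm{sgn}(a)$ times the residue at $b=-a\tau$. After multiplication by $\pi^{-n}\Gamma(n)(-2iy)^{-l}y^n$, this is $e^{2\pi ia\xi\tau}$ times a polynomial in $y^{-1}$ with constant term $|a|^{l-n}|\xi|^{n-1}$.
\end{proof}

The series in Lemma \ref{nearly} is the expansion of a $p$-adic modular form of weight $l$. At ordinary CM points this form has the same values as $G_l$, since there the Hodge splitting is the unit root splitting \cite[Chapters 2 and 5]{K2}. The expansions converge uniformly as $\nu\to\infty$. By the $q$-expansion principle, $G_l/h^M$ therefore tends to a $p$-adic modular function $\mathcal{G}(\cdot,\Phi)$.

Let $\cE_n^\flat$ be formed from $\mathcal{G}$ as $E(n)$ is formed from $G_0$. In the limit only those $a$ which are units at $p$ survive. So $\cE_n^\flat$ has the coefficients (\ref{coef}) for $\kappa=n$, with $|u_p|^{1-n}\mathbf{1}_{\cO_p}(u_p)$ in place of $\mathbf{1}_{\cO_p^\times}(u_p)$. Hence $\cE_n=\prod_\fp(1-q_\fp^{n-1}V_\fp)\cE_n^\flat$, where $V_\fp$ is pullback along the quotient by the connected part of the $\fp$-torsion. This quotient permutes the points of a canonical cycle. Thus
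\begin{equation}\label{flat}
\cE_n(Z)=\prod_\fp(1-q_\fp^{n-1})\,\cE_n^\flat(Z).
\end{equation}

Fix a canonical cycle. By weak approximation we may take $\tau_0\in\fH^d$ and $g_p=1$. Then $\tau_0$ is an element of $\cK$, embedded by a CM type $\Sigma$, and $\cO_p\tau_0+\cO_p=\cO_{\cK,p}$. The sets $\Sigma_p$ and $\bar\Sigma_p$ of $p$-adic places induced by $\Sigma$ and by its conjugate are disjoint. Write $t^\Sigma=\prod_{\sigma\in\Sigma}\sigma(t)$.

Let $\varphi$ be a Schwartz function on $\A_\cK^p$, extended at $p$ by $\mathbf{1}_{\cO_{\cK,p}}$. Put
$$S_l(\varphi)=\frac1{[\cO^\times:\Delta]}\sum_{t\in\cK^\times/\Delta}\varphi(t)\,\bar t^{\,l\Sigma}\,(N_{\cK/\mathbb{Q}}\,t)^{-s}\Big|_{s=n}.$$
Identify $(a,b)$ with $a\tau_0+b$, and so $\Phi$ with $\varphi$. Then $G_l(\tau_0,\Phi)=C(\bar\tau_0-\tau_0)^{-l\Sigma}S_l(\varphi)$, with $C\neq0$ independent of $l$. As $\bar\tau_0-\tau_0$ is a unit at $p$, the limit
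\begin{equation}\label{Sp}
\mathcal{S}(\varphi)=\lim S_l(\varphi)/h(\tau_0)^M=C^{-1}\mathcal{G}(\tau_0,\Phi)
\end{equation}
exists.

\begin{proposition}\label{ratio}
There is a constant $R$ such that, for all $\varphi$,
$$\int|a|^n\mathcal{S}(\varphi(a\,\cdot))\,d^\times a=R\int|a|^nS_0(\varphi(a\,\cdot))\,d^\times a.$$
The integrals are over $\A_\cK^{p\times}$ modulo the elements of $\cK^\times$ which are units at $p$; they are finite sums. In particular $\cE_n^\flat(Z)=R\,E(n)(Z)$.
\end{proposition}
\begin{proof}
If $t\in\cK^\times$ is a unit at $p$, then $\bar t^{\,l\Sigma}\to1$. So both integrands are well defined. Both integrals are linear forms in $\varphi$ which transform under $\A_\cK^{p\times}$ by $|\cdot|^{-n}$. Such a form is unique up to a scalar, by local uniqueness in Tate's theory. The second integral is Tate's convergent zeta integral, so it is nonzero.
\end{proof}

By (\ref{flat}), Theorem \ref{CM} amounts to the equality $R=2^{-d}\zeta_p(n)/\zeta_F(n)$.

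\section{Theta Lifts of the Hasse Invariant}\label{theta}
\subsection{The Hasse Invariant on $\mathrm{SU}(1,n)$}
Let $V=\cK^{n+1}$ with the form $(x,y)=x_0\bar y_0-\sum_{i\geq1}x_i\bar y_i$. Put $Q(x)=(x,x)$, $L=\cO_\cK^{n+1}$, $G'=\mathrm{SU}(V)$ and $\delta=(\tau_0-\bar\tau_0)^{-1}$. Write $V_\mathbb{R}=\bigoplus_{\sigma\in\Sigma}V_\sigma$. Let $K'\subset G'(\A_f)$ be an open compact subgroup which stabilizes $L$, is neat away from $p$, and is maximal at $p$.

Let $z=(z_\sigma)$ with all $Q(z_\sigma)>0$, and let $g\in G'(\A_f)$. Let $A_{z,g}=V_\mathbb{R}/gL$, with complex structure $-i$ on $\mathbb{C}z_\sigma$ and $i$ on $z_\sigma^\perp$. A multiple of $\Tr_{\cK/\mathbb{Q}}\,\delta(x,y)$ is a polarization of degree prime to $p$. The product over $\sigma$ of the forms $(z_\sigma,\cdot)\wedge\det(z_\sigma,\cdot,\dots,\cdot)$ is a top differential $\omega_z$ on $A_{z,g}$.

The Hodge bundle is ample on the minimal compactification of the Siegel moduli space \cite{La}. So, for $l_0$ sufficiently divisible, a power of the Hasse invariant lifts to a Siegel modular form $\mathbf{H}$ of weight $l_0/2$. Put $H(z,g)=\mathbf{H}(A_{z,g},\omega_z)$. This is a holomorphic automorphic form on $G'$, homogeneous of degree $-l_0$ in each $z_\sigma$.

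For nonzero $x\in V$, the function $H(z,g)\prod_\sigma(z_\sigma,x)^{l_0}$ is holomorphic on a product of balls. If $Q(x)\gg0$, let $H^*(x,g)$ be its value at $z=x$. If $Q(x)=0$, let $H^*(x,g)$ be its constant term at the cusp $\cK x$. In both cases
\begin{equation}\label{hom}
H^*(tx,g)=\bar t^{\,l_0\Sigma}H^*(x,g),\qquad t\in\cK^\times.
\end{equation}

\begin{lemma}\label{hasse}
After multiplying $H$ by a constant, the following hold.
\begin{itemize}
\item[(i)] Let $Q(x)\gg0$. Consider the $g\in G'(\A_f)/K'$ such that $x$ lies in $gL_p$ and is primitive at $\bar\Sigma_p$. They fall naturally into packets of size $|NQ(x)|_p^{-n}$, on which $g^p$ is constant. The mean of $H^*(x,g)^M$ over each packet is $\equiv1\bmod pM$.
\item[(ii)] If $Q(x)=0$ and $x$ is primitive in $gL_p$, then $H^*(x,g)h(\tau_0)$ is a $p$-adic unit.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Put $z=x/Q(x)$ and $\Lambda=gL_{\Sigma_p}\cap x^\perp$. The lattice $gL_{\bar\Sigma_p}$ is dual to $gL_{\Sigma_p}$. So the hypothesis says that
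$$gL_{\Sigma_p}=\Lambda+\cO_{\Sigma_p}(z+w)\quad\text{with}\quad w\in Q(x)^{-1}\Lambda/\Lambda.$$
A packet is obtained by fixing $g^p$ and $\Lambda$ and letting $w$ vary.

Choose a basis $y_1,\dots,y_n$ of $x^\perp$ which is also a basis of $\Lambda$. As $\det g=1$, we can arrange that $\det(z,y_1,\dots,y_n)=1$. Let $A_0=(\mathbb{C}^{\bar\Sigma}/\cO_\cK)\times(\mathbb{C}^\Sigma/\cO_\cK)^n$. The basis $x,y_1,\dots,y_n$ defines a quasi-isogeny $A_0\to A_{z,g}$. It pulls $\omega_z$ back to a differential $\omega_0$ independent of $x$ and $g$. The connected part of the Tate module of $A_{z,g}$ is $\cO_{\bar\Sigma_p}x\oplus\Lambda$, so the quasi-isogeny is an isomorphism on formal groups. Fix a trivialization of the formal torus of $A_0$. It follows that $\omega_z=\Omega\,\omega_{\mathrm{can}}$ for one fixed constant $\Omega$, where $\omega_{\mathrm{can}}$ is the differential given by the induced trivialization. Replace $H$ by $\Omega^{l_0/2}H$. Then $H^*(x,g)=\mathbf{H}(A_{z,g},\omega_{\mathrm{can}})$.

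The member $w=0$ of a packet has split $p$-divisible group. The other members have the same connected and \'etale parts, and an extension class which is additive in $w$. By Serre-Tate theory \cite{K3} they have the same reduction. Their moduli are the images of a homomorphism from $Q(x)^{-1}\Lambda/\Lambda$ to the Serre-Tate torus. On this torus $\mathbf{H}(\cdot,\omega_{\mathrm{can}})$ is an integral power series $\equiv1\bmod p$, so its $M$-th power is $\equiv1\bmod pM$. By orthogonality of characters, the mean of an integral power series over a finite subgroup of a formal torus is integral. This proves (i).

(ii) Choose an isotropic $x'\in V\cap gL_p$ with $(x',x)=1$, and put $z_\tau=x'+\delta\tau x$. Let $X_\tau=\mathbb{C}^d/(\cO\tau+\cO)$. Then $A_{z_\tau,g}$ is prime-to-$p$ isogenous to $(\cO_\cK\otimes_\cO X_\tau)\times(\mathbb{C}^\Sigma/\cO_\cK)^{n-1}$, and $\omega_{z_\tau}$ is a constant multiple of the standard differential. So $H(z_\tau,g)$ is a constant multiple of a Hilbert modular form, of level prime to $p$, which lifts the same power of the Hasse invariant as $h$. Hence $H(z_\tau,g)/h(\tau)$ has the same absolute value at the cusp $\infty$ as at the ordinary point $\tau_0$. At $\infty$ this absolute value is that of $H^*(x,g)$. Finally $Q(z_{\tau_0})=1$, so $H(z_{\tau_0},g)$ is a unit by (i).
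\end{proof}

\subsection{Local Densities}
Let $\mu_m=dx/dQ$ be the gauge measure on the variety $V_m$ of nonzero vectors with $Q(x)=m$. For finite $v$ let $D_v(m)=\mu_m(L_v\cap V_m(F_v))$, and put $\fS(m)=\prod_{v<\infty}D_v(m)$.

The function $D_v$ is continuous, and its Fourier transform is $b\mapsto\int_{L_v}\psi(bQ(x))dx$ \cite{We}. Since $n+1$ is even, this transform is a constant times $|b|^{-n-1}$ for large $|b|$. Let $T$ be the set of primes dividing $2\,\mathrm{disc}(\cK)$; none of them divides $p$. For $v\notin T$ the transform is $\max(1,|b|)^{-n-1}$. Therefore $D_v$ is supported on $\cO_v$, and there
\begin{equation}\label{dens}
D_v(m)=(1-q_v^{-n-1})\sum_{i=0}^{\mathrm{ord}_vm}q_v^{-in}\quad(v\notin T),\qquad D_v(m)=a_v(m)+b_v|m|_v^n\quad(v\in T),
\end{equation}
with $a_v$ locally constant and $b_v$ constant. Note that $\fS(0)>0$.

Let $\fS^\flat(m)$ be defined like $\fS(m)$, using only the vectors which are primitive at $\bar\Sigma_p$. This replaces $D_\fp$ by the constant $1-q_\fp^{-n-1}$ on $\cO_\fp$.

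\subsection{The Theta Lift}
For $g\in G'(\A_F)$ and $x\in V$, write $(x_0,\dots,x_n)$ for the coordinates of $g_\sigma^{-1}x$, and $r_\sigma=\sum_{i\geq1}|x_i|^2$. Put
$$\theta(\tau,g)=(Ny)^n\sum_{x\in g_fL}\ \prod_\sigma\bar x_0^{\,l}\,e^{2\pi i\tau_\sigma\sigma(Q(x))-4\pi y_\sigma r_\sigma}.$$
This is a Siegel theta series. In $\tau$ it has parallel weight $l+1-n$, and a level which is prime to $p$ and independent of $l$. Let $z_0=(1,0,\dots,0)$, and define
$$\Theta_M(\tau)=I^{-1}\int_{G'(F)\backslash G'(\A_F)}\theta(\tau,g)\,H(g_\infty z_0,g_f)^Mdg,\qquad I=\prod_\sigma y_\sigma^n\int_{V_m(\mathbb{R})}e^{-4\pi y_\sigma r_\sigma}\mu_m.$$
Here $dg$ is the Tamagawa measure. For $m\geq0$, the measure $\mu_m$ pushes forward to a fixed multiple of Lebesgue measure in $x_1,\dots,x_n$. So $I$ is independent of $y$ and of $m\geq0$.

\begin{proposition}\label{lift}
$\Theta_M$ is a holomorphic Hilbert modular form. Its Fourier coefficients satisfy
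$$a_M(m)\to\fS^\flat(m)\ \text{ uniformly for }m\gg0,\qquad a_M(0)\to R\,\fS(0).$$
\end{proposition}
\begin{proof}
\emph{Convergence.} On a Siegel set attached to an isotropic line, apply Poisson summation along that line. Every term decreases rapidly, except those of frequency zero with $x$ orthogonal to the line. These vanish, because $\int_\mathbb{C}\bar t^{\,i}e^{-|t|^2}dt=0$ for $i>0$. So $\theta$ is rapidly decreasing in $g$. The same holds with $\bar x_i\bar x_0^{\,l-1}$ in place of $\bar x_0^{\,l}$ at one place.

\emph{Holomorphy.} At a place $\sigma$, the complexified Lie algebra of $G'$ contains the vector fields $X_i=\bar x_0\partial_{\bar x_i}+x_i\partial_{x_0}$. They kill $\bar x_0=(g_\sigma z_0,x)$ for all $x$, so they kill $H(g_\infty z_0,g_f)$. We have
$$\sum_{i\geq1}X_i\bigl(\bar x_i\bar x_0^{\,l-1}e^{-4\pi yr}\bigr)=(n-4\pi yr)\,\bar x_0^{\,l}e^{-4\pi yr}=y^{1-n}\partial_y\bigl(y^n\bar x_0^{\,l}e^{-4\pi yr}\bigr).$$
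Integration by parts gives $\partial\Theta_M/\partial\bar\tau_\sigma=0$. By Koecher's principle only $m=0$ and $m\gg0$ occur in $\Theta_M$.

\emph{The coefficients with $m\gg0$.} Fix $x\in V_m(F)$. By Witt's theorem $G'$ is transitive on $V_m$, both rationally and adelically. Let $Z(m)$ be the finite set $G'_x(F)\backslash\{g:x\in gL\}/K'$. Unfolding, and the mean value property of holomorphic functions, give
$$a_M(m)=c\,(Nm)^{-n}\sum_{g\in Z(m)}H^*(x,g)^M,$$
with $c$ independent of $m$ and $M$. For $M=0$ the same term can instead be unfolded to an integral over $V_m(\A_F)$. The stabilizer $G'_x$ has Tamagawa number one, so we obtain Siegel's formula $c\,(Nm)^{-n}\#Z(m)=\fS(m)$. Counting only the $g$ for which $x$ is primitive at $\bar\Sigma_p$ gives $\fS^\flat(m)$ in the same way.

By neatness, $G'_x(F)$ permutes the packets of Lemma \ref{hasse}(i) freely. So the primitive $g$ contribute $\fS^\flat(m)$, with an error of absolute value at most $|cpM|_p$. For any other $g$ write $x=tx'$. Here $t\in\cK^\times$ is a unit at $\Sigma_p$, and $x'$ is primitive at $\bar\Sigma_p$. Apply Lemma \ref{hasse}(i) to $x'$ and use (\ref{hom}). The packet of $g$ then contributes at most $|c|_p|\bar t^{\,\Sigma}|_p^{l-n}\le|c|_p\,p^{n-l}$ in absolute value. Both bounds are independent of $m$.

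\emph{The constant term.} Fix an isotropic line $\cK x$, with stabilizer $P$. The sum of the terms of $\theta$ on this line decreases rapidly both as the height of $g$ tends to $0$ and, by Poisson summation, as it tends to $\infty$. So we may unfold $a_M(0)$ to an absolutely convergent integral over $P(F)\backslash G'(\A_F)$.

First integrate over $G'_x(F)\backslash G'_x(\A_F)$. This quotient is compact of volume one, since $G'_x$ is an extension of a definite $\mathrm{SU}(n-1)$ by a unipotent group. The integration replaces $H^M\prod_\sigma\bar x_0^{\,l}$ by an average of the numbers $H^*(x,g)^M$. What remains is an integral against $\mu_0$ over $\cK^\times\backslash V_0(\A_F)$. It fibres over the compact space $\A_\cK^\times\backslash V_0(\A_F)$, and $a\in\A_\cK^\times$ scales $\mu_0$ by $|a|^n$. The integral over a fibre is Hecke's integral for the continuation of the series $S_l$, with an Archimedean factor independent of $l$. We obtain a finite sum
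\begin{equation}\label{const}
a_M(0)=\sum_ic_i\int|a|^n\,\eta_{i,M}(a)\,S_l(\varphi_i(a\,\cdot))\,d^\times a,
\end{equation}
with the integral as in Proposition \ref{ratio}. Here $\varphi_i(t)=\mathbf{1}_{\hat L}(tx_i)$, for vectors $x_i\in V_0(\A_f)$ which are primitive at $p$. The number $\eta_{i,M}(a)$ is a weighted mean of finitely many $H^*(x,g)^M$ with $g^{-1}x=ax_i$. The constants $c_i$ and the weights do not depend on $M$.

For $M=0$ the integral converges absolutely and unfolds further to $V_0(\A_F)$. So for $M=0$ the right side of (\ref{const}) is $\fS(0)$. As $\nu\to\infty$, Lemma \ref{hasse}(ii) gives $\eta_{i,M}(a)h(\tau_0)^M\to1$. Now (\ref{Sp}) and Proposition \ref{ratio} give $a_M(0)\to R\,\fS(0)$.
\end{proof}

\noindent\underline{Proof of Theorem \ref{CM}}
\begin{proof}
Put $w=l+1-n$. Let $\sigma^T_{w-1}(m)$ be the sum of $N\mathfrak{a}^{w-1}$ over the divisors $\mathfrak{a}$ of $m$ which are prime to $T$. For each $T'\subset T$, a stabilization of the level one Eisenstein series of weight $w$ has coefficients $\sigma^T_{w-1}(m)\prod_{v\in T'}|m|_v^{1-w}$, for $0\ll m\in\cO$. Its constant term is $2^{-d}\zeta_F^T(1-w)$ if $T'$ is empty, and zero otherwise. Multiplying the $m$-th coefficient by $a_v(m)$, for all $m$ including $0$, is a finite linear combination of translations. So it preserves modularity.

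Combine these series according to (\ref{dens}). We get forms $E_M$ of weight $w$, and of a fixed level prime to $p$, whose coefficients at $m\gg0$ tend uniformly to $\fS^\flat(m)$. Their constant terms tend to
$$2^{-d}\zeta_p^T(n)\prod_{v\notin T}(1-q_v^{-n-1})\prod_{v\in T}a_v(0)=2^{-d}\frac{\zeta_p(n)}{\zeta_F(n)}\,\fS(0).$$

Restrict $\Theta_M-E_M$ to the diagonal. This gives elliptic modular forms of weight $dw$ and fixed level prime to $p$, whose non-constant coefficients tend uniformly to zero. Suppose the constant terms did not tend to zero. Dividing by them along a subsequence, we would get forms whose expansions tend uniformly to $1$. By the theorem of Serre and Katz (\cite{S2}, \cite[\S4.4]{K1}), their weights would tend to $0$ in $\mathbb{Z}_p$. But $dw\to d(1-n)\neq0$.

Since $\fS(0)\neq0$, we conclude that $R=2^{-d}\zeta_p(n)/\zeta_F(n)$.
\end{proof}

\section{Trace Formulas}\label{trace}
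We now work at Iwahori level, in a weight with all $k_\sigma\geq n+4$. Let $t$ be the Hecke operator of a double coset away from $p$, and let $r\geq1$.

\subsection{Fixed Points}
A fixed point $x$ of the correspondence $U_p^rt$ on $X$ is given by a triple $(\tau,g,\gamma)$. Here $\gamma\in G(F)$, $\gamma\tau=\tau$, and $g^{-1}\gamma^{-1}g$ lies in the double coset of $U_p^rt$. The element $\gamma$ is taken modulo $F^\times\cap K$. The branch of the correspondence through $x$ acts on the fibre of the weight sheaf by a scalar $\lambda_x$. It acts on the tangent space with eigenvalues $\rho_\sigma=\sigma(\gamma)'(\tau_\sigma)$. Put
$$w_x=\lambda_x\prod_\sigma(1-\rho_\sigma)^{-1}.$$

At $p$, any element of the double coset is integral and triangular modulo $p$. It has unit trace and determinant of valuation $r$. So $\gamma$ has distinct eigenvalues, the CM field $\cK=F(\gamma)$ is split above $p$, and $|\rho_\sigma|_p=p^{\pm r}$. Moreover $\cO_p[\gamma^{-1}]=\cO_{\cK,p}$ preserves the lattice $g_p\cO_p^2$ and its Iwahori structure.

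Given $(g,\gamma)$, there are $2^d$ choices of $\tau$, one for each CM type of $\cK$. For exactly one of them the abelian variety is ordinary and the Iwahori structure is the connected subgroup, that is, $x$ lies over $Y$. Let $\mathrm{Fix}_r$ be the set of these points. Since $d\phi\equiv0\bmod p$, on $\mathrm{Fix}_r$ we have $|\rho_\sigma|_p=p^r$. Also $|p^{dr}\lambda_x|_p$ is bounded there. Hence
\begin{equation}\label{bound}
|w_x|_p\ \text{ is bounded on }\mathrm{Fix}_r,\text{ independently of }r.
\end{equation}
The set $\mathrm{Fix}_r$ is a finite union of canonical CM cycles, and $\lambda_x$ and the $\rho_\sigma$ are constant on each of them. Replacing $\tau_\sigma$ by $\bar\tau_\sigma$ changes $(\lambda_x,\rho_\sigma)$ into $(\lambda_x\rho_\sigma^{-k_\sigma},\rho_\sigma^{-1})$. It does not change the value of $E(n)$.

\subsection{$p$-adic Picture}
We write a function for the operator of multiplication by it.

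\begin{proposition}\label{ptrace}
Let $\cE$ be an analytic function on $Y$ which vanishes at the cusps. Then, on ordinary cusp forms,
$$\Tr(e\,t\,\cE)=\lim_{\nu\to\infty}\sum_{x\in\mathrm{Fix}_{\nu!}}w_x\,\cE(x).$$
\end{proposition}
\begin{proof}
By (\ref{bound}) and the continuity of $e$, we may assume that $\cE$ is overconvergent and defined over a finite extension of $\mathbb{Q}_p$. On overconvergent forms $U_p^{\nu!}\to e$ in the operator norm. So it suffices to prove that $\Tr(U_p^rt\,\cE)=\sum_{\mathrm{Fix}_r}w_x\cE(x)$ for large $r$.

Let $a,b_0:W\to Y$ be the finite maps which define $t$, and put $b=\phi^rb_0$. Let $\mathcal{A}$ and $\mathcal{B}$ be the rings of overconvergent functions on $Y$ and $W$. Let $\mathcal{M}$ be the finite $\mathcal{A}$-module of overconvergent cusp forms. For $u\in\mathcal{B}$ put
$$\Psi_u=U_p^r\circ\mathrm{tr}_{b_0}\circ u\circ a^*.$$
This operator is compact on forms of sufficiently small radius, and its trace does not depend on the radius. We use the formal properties of this trace \cite{S1}, shrinking the radius and enlarging the field as needed.

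For $v\in\mathcal{A}$ we have $v\Psi_u=\Psi_{u\,b^*v}$ and $\Psi_uv=\Psi_{u\,a^*v}$. These have the same trace. So $u\mapsto\Tr\Psi_u$ factors through $\mathcal{B}/J$, where $J$ is generated by all $a^*v-b^*v$. The ring $\mathcal{B}/J$ is Artinian. It is supported on $\mathrm{Fix}_r$, where it is reduced because $\rho_\sigma\neq1$, and on some cusps.

Let $x$ be such a cusp, and let $\mathfrak{m}$ be the maximal ideal of $a(x)=b(x)$. The ideal $J'$ generated by $a^*\mathfrak{m}$ in the completed local ring at $x$ is primary to the maximal ideal $\mathfrak{m}_x$. The $q$-order of the elements of $b^*\mathfrak{m}$ tends to infinity with $r$. By Chevalley's lemma they lie in $\mathfrak{m}_xJ'$ for large $r$. By Nakayama's lemma, $J=J'$ at $x$. Since $\cE\in\mathfrak{m}$, the cusp contributes nothing to $\Tr\Psi_{a^*\cE}$.

It remains to find the coefficient $w_x'$ of $u(x)$ in $\Tr\Psi_u$, for $x\in\mathrm{Fix}_r$. By prime avoidance, choose $v_1,\dots,v_d\in\mathcal{A}$ which are local parameters at $a(x)$, and whose common zero set $Z_0$ is finite and contains no cusp. As $a$ is \'etale at $x$, we can write $b^*v_i=\sum_jc_{ij}\,a^*v_j$, with $c_{ij}\in\mathcal{B}[1/s]$ and $s(x)\neq0$. The matrix $c(x)$ has eigenvalues $\rho_\sigma^{-1}$. Choose $u$ divisible by a high power of $s$, with $u(x)=1$, and vanishing to high order at the other points of $b^{-1}(Z_0)$ and of the support of $\mathcal{B}/J$.

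The Koszul complex $\mathcal{M}\otimes\wedge^\bullet\mathcal{A}^d$ of the $v_i$ is exact except in degree $d$, where its cohomology is $\mathcal{M}/(v)\mathcal{M}$. The operators $\Psi_{u\wedge^ic}$ form a compact endomorphism of this complex. Therefore
$$w'_x\det(1-c(x))=\Tr\Psi_{u\det(1-c)}=(-1)^d\,\Tr\bigl(\Psi_{u\det c}\,\big|\,\mathcal{M}/(v)\mathcal{M}\bigr).$$
In characteristic zero $b$ is \'etale away from the cusps, so its trace map is a sum over fibres. By the choice of $u$, only $x$ contributes to the last trace, which is thus $\lambda_x\det c(x)$. Hence $w'_x=\lambda_x/\det(1-c(x)^{-1})=w_x$.
\end{proof}

\subsection{Archimedean Picture}
Let $\Hol$ be the orthogonal projection to holomorphic cusp forms. Write the Legendre polynomial as $P_{n-1}(1+2X)=\sum_ip_iX^i$, and put $P_\sigma(X)=\sum_ip_i\binom{k_\sigma-2}{i}^{-1}X^i$. Note that $P_\sigma(0)=1$.

\begin{proposition}\label{ctrace}
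On classical cusp forms,
$$\Tr\bigl(U_p^r\,t\,\Hol\,E(n)\bigr)=\sum_{x\in\mathrm{Fix}_r}w_x\,E(n)(x)\prod_\sigma\Bigl[P_\sigma\Bigl(\frac1{1-\rho_\sigma}\Bigr)-\rho_\sigma^{1-k_\sigma}P_\sigma\Bigl(\frac1{1-\rho_\sigma^{-1}}\Bigr)\Bigr].$$
\end{proposition}
\begin{proof}
The trace is the integral over $X$ of $E(n)$ times the Bergman kernel $\sum_\gamma B_\gamma(\tau)$. The sum is over the $\gamma$ of totally positive determinant with $g^{-1}\gamma^{-1}g$ in the double coset. Up to the automorphy factor and the scalar which normalizes $U_p^rt$,
$$B_\gamma(\tau)=\prod_\sigma\frac{k_\sigma-1}{4\pi}\Bigl(\frac{\tau_\sigma-\bar\tau_\sigma}{\gamma\tau_\sigma-\bar\tau_\sigma}\Bigr)^{k_\sigma}.$$
Unfold $E(n)$ to the quotient by $B(F)$. Let $\eta$ be the height function there, so that $\Phi_n\ll\eta^n$ and the radial measure is $d\eta/\eta^2$.

We first check convergence. We have $|B_\gamma|\asymp\prod_\sigma C_\sigma^{-k_\sigma}$, where $C_\sigma=\cosh\frac12\mathrm{dist}(\tau_\sigma,\gamma\tau_\sigma)$. A ball of radius one covers its image in $X$ at most $O(\max(\eta,\eta^{-1}))$ times. Hence $\sum_\gamma\prod_\sigma C_\sigma^{-3}\ll\max(\eta,\eta^{-1})$. For $\gamma\notin B(F)$ we also have $\prod_\sigma C_\sigma\gg\eta$. With $k=\min k_\sigma$, this gives
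$$\sum_{\gamma\notin B(F)}|B_\gamma|\ll\min(\eta^{-1},\eta^{4-k}).$$
This is integrable against $\eta^{n-2}d\eta$, because $3\le n\le k-4$.

The $\gamma\in B(F)$ have distinct eigenvalues. So the integral of their sum over the unipotent radical has a factor $\int_\mathbb{R}(b+iy')^{-k_\sigma}db=0$, and they contribute nothing.

Next take a $B(F)$-conjugacy class of elements $\gamma\notin B(F)$ which are hyperbolic at some $\sigma$. The centralizer of $\gamma$ in $B(F)$ is central. So the contribution of the class has the factor $\int_{\fH^\pm}|y|^nB_{\gamma,\sigma}(\tau)\,dx\,dy/y^2$. Conjugate $\sigma(\gamma)$ to $\tau\mapsto\lambda\tau$, with $1\neq\lambda>0$, and write $\tau=(v+i)/u$ with $u\in\mathbb{R}^\times$. After rescaling $u$, the factor is a multiple of
$$\int_\mathbb{R}\bigl((\lambda-1)v+i(\lambda+1)\bigr)^{-k_\sigma}\int_\mathbb{R}\frac{|u|^{n-1}du}{((u-v)^2+1)^n}\,dv.$$
As $n$ is odd, the inner integral is a polynomial in $v$ of degree $n-1$. The outer integral then vanishes by Cauchy's theorem.

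The totally elliptic classes do not meet $B(F)$, and for them we fold the Eisenstein series back. This gives the sum, over all fixed points $x$, of $\int B_\gamma E(n)$ over the component containing $x$. Use the disc model centred at $x$, and let $u$ be the squared radius in the variable $\sigma$. Since $E(n)$ has Laplace eigenvalue $n(n-1)$, averaging it over a circle multiplies its central value by $P_{n-1}(\frac{1+u}{1-u})$. So the term of $x$ is $\lambda_xE(n)(x)$ times the product over $\sigma$ of
$$(k_\sigma-1)\int_0^1\frac{(1-u)^{k_\sigma-2}}{(1-\rho_\sigma u)^{k_\sigma}}\,P_{n-1}\Bigl(\frac{1+u}{1-u}\Bigr)du=\frac1{1-\rho_\sigma}\,P_\sigma\Bigl(\frac1{1-\rho_\sigma}\Bigr).$$
The last equality is a sum of beta integrals in the variable $u/(1-u)$. Collecting the $2^d$ points attached to each $(g,\gamma)$ gives the formula.
\end{proof}

\section{Proof of the Factorization}\label{final}
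\begin{theorem}\label{transfer}
Suppose all $k_\sigma\geq n+4$, and let $j\in\{n,1-n\}$. Let $f_1$ be an ordinary form in a cuspidal representation $\pi$. Let $\ell$ be a linear form on ordinary cusp forms which factors through the projection to $\pi$. Then for every $\Phi$,
$$\ell\bigl(e(f_1\cdot\cE_j(\Phi))\bigr)=c_n\,\ell\bigl(e\,\Hol(f_1\cdot E(\Phi,j))\bigr).$$
\end{theorem}
\begin{proof}
By (\ref{feq}) we may take $j=n$. Choose $K^p$ fixing $f_1$ and $\Phi$. The product over $\sigma$ in Proposition \ref{ctrace} is $1+O(p^r)$, and it is constant on each cycle in $\mathrm{Fix}_r$. Multiply that formula by $c_n$ and apply Theorem \ref{CM} to each cycle. Using (\ref{bound}) and the boundedness of $\cE_n$, we get
$$c_n\Tr\bigl(U_p^r\,t\,\Hol\,E(n)\bigr)=\sum_{x\in\mathrm{Fix}_r}w_x\,\cE_n(x)+O(p^r).$$
Let $r=\nu!\to\infty$. Proposition \ref{ptrace} gives
$$c_n\Tr(e\,t\,\Hol\,E(n))=\Tr(e\,t\,\cE_n).$$
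By linearity this holds for all $t$ in the Hecke algebra of $G(\A^p)$ of level $K^p$.

The ordinary part of each local component at $p$ has dimension at most one. By strong multiplicity one, the ordinary cusp forms therefore form a multiplicity free semisimple module over this algebra. By the density theorem, some $t$ acts on them by $f'\mapsto\ell(f')f_1$. For this $t$ the identity of traces is the assertion.
\end{proof}

\begin{lemma}\label{unfold}
With $f$ and $\Phi_\fN$ as in Definition \ref{RS}, the number $\mathrm{pr}_f\bigl(e\,\Hol(f\cdot E(\Phi_\fN,s))\bigr)$ equals
$$\frac{D^{s-\frac32}}{2N\fN}\prod_\sigma\frac{\Gamma(s)\Gamma(s+k_\sigma-1)}{(2\pi)^{2s-2}\Gamma(k_\sigma)}\prod_{\fp|p}\frac{(1-\xi_\fp q_\fp^{s-1})(1-\xi_\fp q_\fp^{-s})}{(1-\xi_\fp)(1-\xi_\fp q_\fp^{-1})}\cdot\zeta_F^S(s)\frac{L^S(s,\ad\pi)}{L^S(1,\ad\pi)}.$$
\end{lemma}
\begin{proof}
The functional $\mathrm{pr}_f\circ e\circ\Hol$ is the pairing with a pure tensor in $\tilde\pi$. So we have a Rankin-Selberg integral, which is an Euler product \cite{Ja}. We first compute its factors up to constants.

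At $\sigma$ the factor is $(2\pi)^{-2s}\Gamma(s)\Gamma(s+k_\sigma-1)$. The conductor of $\psi$ contributes $D^{s}$. At $v\in S$ there is no further factor. Indeed, the section is supported on $B(F_v)K_0(\fN)_v$, and the Kirillov function of $f$ is supported on one coset of $\cO_v^\times$. At $v\notin S$, spherical vectors give $L(s,\pi_v\times\tilde\pi_v)$.

At $\fp|p$ we must pass from spherical to ordinary vectors. Drop the index $\fp$. The local integral defines an endomorphism $A$ of $\pi_\fp$ which commutes with $\mathrm{GL}_2(\cO_\fp)$. Scale it so that it fixes the spherical vector $v_0$. Let $v_1$ be the multiple of $\mathrm{diag}(\varpi^{-1},1)v_0$ with $U_\fp v_1=v_0$. The ordinary vector is $v_0-\beta v_1$. The ordinary functional takes the values $\alpha/(\alpha-\beta)$ and $1/(\alpha-\beta)$ on $v_0$ and $v_1$. The Hecke eigenvalue of $v_0$ gives an orthogonal decomposition $v_1=cv_0+v'$, with
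$$c=\frac{\alpha+\beta}{\alpha\beta(q+1)},\qquad u:=\frac{\|v'\|^2}{\|v_1\|^2}=\frac{(q\alpha-\beta)(q\beta-\alpha)}{\alpha\beta(q+1)^2}.$$
Write $Av'=(1-\epsilon)v'$. By the invariance of the integral and the Hecke eigenvalue of the section,
$$1-u\epsilon=\langle Av_1,v_1\rangle/\|v_1\|^2=(q^s+q^{1-s})/(q+1).$$
So the extra factor at $\fp$ is
$$1+\beta\epsilon\,\frac{1-c\alpha}{\alpha-\beta}=\frac{(1-\xi q^{s-1})(1-\xi q^{-s})}{(1-\xi)(1-\xi q^{-1})}.$$

This proves the lemma up to a constant, which we fix by comparing residues at $s=1$. Since $\mathrm{pr}_f(f)=1$, the left side has the same residue as $E(\Phi_\fN,s)$. From the constant term of the Eisenstein series, this residue is $\mathrm{Res}_{s=1}\zeta_F^S(s)/(2\sqrt D\,N\fN)$. The stated expression has the same residue.
\end{proof}

\noindent\underline{Proof of Theorems \ref{main} and \ref{family}}
\begin{proof}
Apply Theorem \ref{transfer} to $f$, $\mathrm{pr}_f$ and $\Phi_\fN$, and use Lemma \ref{unfold}. For $j=n$ the factor $\zeta_F(n)$ cancels the denominator of $c_n$, and we get Theorem \ref{main}. For $j=1-n$ the same happens after using the functional equation
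$$\Gamma(s)^d\zeta_F(s)=D^{\frac12-s}\Bigl(\frac{(2\pi)^s}{2\cos(\pi s/2)}\Bigr)^d\zeta_F(1-s).$$

The function $\zeta_p^S$ is nonzero on every component of the space of characters $\kappa$. By Theorem \ref{main}, the quotient $\cL^S(\mathbf{f}\otimes\mathbf{f}^\vee,\kappa)/\zeta_p^S(\kappa)$ has the interpolation property of Theorem \ref{family}. For each $n$ the admissible $\pi$ are Zariski dense in the family. The integers $n$ and $1-n$ are Zariski dense among all $\kappa$. So the interpolation property determines $\cL^S(\ad\mathbf{f},\kappa)$, and this function is the quotient.
\end{proof}

\begin{thebibliography}{AIP}
\bibitem[AIP]{AIP} F. Andreatta, A. Iovita, V. Pilloni, On overconvergent Hilbert modular cusp forms, Ast\'erisque 382 (2016).
\bibitem[BH]{BH} A. Betina, M.-L. Hsieh, CM congruence and trivial zeros of the Katz $p$-adic $L$-functions for CM fields, arXiv:2202.07286.
\bibitem[BS]{BS} K. B\"uy\"ukboduk, R. Sakamoto, $\mathcal{L}$-invariants, $p$-adic heights and factorization of $p$-adic $L$-functions, arXiv:2006.02264.
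\bibitem[Da]{Da} S. Dasgupta, Factorization of $p$-adic Rankin $L$-series, Invent. Math. 205 (2016).
\bibitem[DR]{DR} P. Deligne, K. Ribet, Values of abelian $L$-functions at negative integers over totally real fields, Invent. Math. 59 (1980).
\bibitem[Gr]{Gr} B. Gross, On the factorization of $p$-adic $L$-series, Invent. Math. 57 (1980).
\bibitem[H1]{H1} H. Hida, $p$-adic $L$-functions for base change lifts of $\mathrm{GL}_2$ to $\mathrm{GL}_3$, in Automorphic Forms, Shimura Varieties, and $L$-functions II, 1990.
\bibitem[H2]{H2} H. Hida, On $p$-adic $L$-functions of $\mathrm{GL}(2)\times\mathrm{GL}(2)$ over totally real fields, Ann. Inst. Fourier 41 (1991).
\bibitem[H3]{H3} H. Hida, $p$-adic Automorphic Forms on Shimura Varieties, Springer, 2004.
\bibitem[Ja]{Ja} H. Jacquet, Automorphic Forms on $\mathrm{GL}(2)$, Part II, Lecture Notes in Math. 278.
\bibitem[JZ]{JZ} H. Jacquet, D. Zagier, Eisenstein series and the Selberg trace formula II, Trans. Amer. Math. Soc. 300 (1987).
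\bibitem[K1]{K1} N. Katz, $p$-adic properties of modular schemes and modular forms, in Lecture Notes in Math. 350.
\bibitem[K2]{K2} N. Katz, $p$-adic $L$-functions for CM fields, Invent. Math. 49 (1978).
\bibitem[K3]{K3} N. Katz, Serre-Tate local moduli, in Lecture Notes in Math. 868.
\bibitem[Ku]{Ku} S. Kudla, On certain arithmetic automorphic forms for $\mathrm{SU}(1,q)$, Invent. Math. 52 (1979).
\bibitem[La]{La} K.-W. Lan, Arithmetic Compactifications of PEL-type Shimura Varieties, Princeton, 2013.
\bibitem[Mo]{Mo} P. Monsky, Formal cohomology III: fixed point theorems, Ann. of Math. 93 (1971).
\bibitem[Ro]{Ro} G. Rosso, Derivative at $s=1$ of the $p$-adic $L$-function of the symmetric square of a Hilbert modular form, Israel J. Math. 215 (2016).
\bibitem[Sc]{Sc} C.-G. Schmidt, $p$-adic measures attached to automorphic representations of $\mathrm{GL}(3)$, Invent. Math. 92 (1988).
\bibitem[S1]{S1} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, Publ. Math. IH\'ES 12 (1962).
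\bibitem[S2]{S2} J.-P. Serre, Formes modulaires et fonctions z\^eta $p$-adiques, in Lecture Notes in Math. 350.
\bibitem[TX]{TX} Y. Tian, L. Xiao, $p$-adic cohomology and classicality of overconvergent Hilbert modular forms, Ast\'erisque 382 (2016).
\bibitem[Wa]{Wa} X. Wan, Iwasawa theory for $\mathrm{U}(r,s)$, Bloch-Kato conjecture and functional equation, arXiv preprint, 2019.
\bibitem[We]{We} A. Weil, Sur la formule de Siegel dans la th\'eorie des groupes classiques, Acta Math. 113 (1965).
\bibitem[Za]{Za} D. Zagier, Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields, in Lecture Notes in Math. 627.
\end{thebibliography}
\end{document}
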